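\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\noindent{\large\bf The common zeros of two Gaussian random holomorphic
functions on $\C^2$, and the exact rate of their hole probability}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract}\par
Two independent flat Gaussian entire functions on $\C^2$ vanish together
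on a stationary random set of points. We prove that this set misses the
ball of radius $r$ with probability $e^{-(\kappa+o(1))r^6}$, where
$\kappa\approx0.64$ is given by an explicit integral. For this model, that
answers two questions of Shiffman, Zelditch and Zrebiec, on exact decay
rates and on simultaneous zeros. We also prove that the hole leaves no
macroscopic trace on either function: conditioned on not meeting in the
ball, both zero curves remain uniformly distributed.

\section{Introduction}

The solutions of a random system of $n$ holomorphic equations in $n$
unknowns form a point process. Its hole probability, the chance that a
given region contains no solution, is well understood when $n=1$. In
several variables, sharp results have been confined to a single equation,
whose zero set is a hypersurface. In this paper we determine the
logarithmic asymptotics of the hole probability for the basic system of two
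equations in two unknowns.

For the flat Gaussian entire function of one variable, Sodin and Tsirelson
\cite{ST} showed that $-\log\Prob(Hole_r)$ has order $r^4$. Nishry
\cite{Ni} found the constant $e^2/4$, and Ghosh and Nishry \cite{GN}
described the zeros on the hole event. Related results for polynomials and
on compact Riemann surfaces are in \cite{ZZ}, \cite{DGW} and \cite{WX}.
For one function on $\C^n$, Zrebiec \cite{Zr} proved that the order is
$r^{2n+2}$. Shiffman, Zelditch and Zrebiec \cite{SZZ} extended this to
sections of positive line bundles, and posed two questions. Is there an
exact rate of decay? What happens for the point process of simultaneous
zeros of $n$ independent sections? Zhu \cite{Zhu} answered the first
question for one $SU(n+1)$ polynomial on polydiscs of radius at least one.

For simultaneous zeros, the correlations were computed by Bleher, Shiffman
and Zelditch \cite{BSZ}, who found that the repulsion familiar from one
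variable disappears when $n\geq2$. Deviation estimates go back to Dinh and
Sibony \cite{DS}, and central limit theorems were recently proved by Guo
\cite{Guo}. To our knowledge, the literature does not contain even the
order of the logarithm of the hole probability. The method of \cite{ST},
\cite{Zr} and \cite{SZZ} detects a hole as a large deviation of the
logarithm of the modulus in $L^1$. Theorem \ref{Curves} below shows that a
typical hole for a system produces no such deviation.

Let $\psi_1$ and $\psi_2$ be independent copies of
$$\psi(z)=\sum_{j\in{\mathbb N}^2}\omega_j\frac{z^j}{\sqrt{j!}},\qquad z\in\C^2,$$
where the $\omega_j$ are independent standard complex Gaussian random
variables. The expected number of common zeros in $B(0,r)$ is $r^4$. Put
$$Hole_r=\{\psi_1\text{ and }\psi_2\text{ have no common zero in }B(0,r)\}.$$
We prove the following two theorems.

\begin{theorem}\label{Hole}
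Let $A(x)=x-x\log x$. Then
$$\lim_{r\to\infty}\frac{-\log\Prob(Hole_r)}{r^6}
=\kappa:=2\iint_{0<x<y}\big(A(y)-A(x)\big)^+\,dx\,dy.$$
\end{theorem}

\begin{theorem}\label{Curves}
For all $R,\eps>0$ there is $c>0$ such that, for $i=1,2$ and all large $r$,
$$\Prob\left(\int_{B(0,R)}\Big|\frac{\log|\psi_i(rz)|^2}{r^2}-|z|^2\Big|\,dm(z)>\eps
\ \Bigg|\ Hole_r\right)\leq e^{-cr^6}.$$
\end{theorem}

Here and below $dm$ is Lebesgue measure. By the Poincar\'e--Lelong
formula, Theorem \ref{Curves} implies that the zero current of
$\psi_i(rz)$, divided by $r^2$, still converges to
$\frac{\sqrt{-1}}{2\pi}\partial\overline\partial|z|^2$ after conditioning
on the hole.

Numerically $\kappa\approx0.64$. The usual way of making a hole, in which
the constant term of one function dominates all its other terms, has the
much larger cost $\int_0^e yA(y)\,dy=e^3/9\approx2.23$. Our construction
instead makes $\psi_1$ and $\psi_2$ close, inside the ball, to functions
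of one homogeneous polynomial of high degree.

Most of the work goes into the upper bound for the probability. We attach
a Toeplitz determinant to each function and show that the product of the
two has a small expectation. This step bounds the joint density of Gaussian
values by a covariance determinant, an idea used in \cite{Ni} and
\cite{Zhu}. We then show that a hole forces the product to be large.
Slicing by lines through the origin factors the determinants, and on each
line the residue theorem on the curve $\{\psi_1=0\}$ gives a duality
between the two factors. An inequality in one variable, Lemma
\ref{Second}, turns this duality into the exact constant. The duality is
bilinear, and we do not treat $n\geq3$.

\section{The rescaled functions and their Hilbert space}

We write $N=r^2$, which need not be an integer, and work with
$$\Psi(z)=(f(z),g(z))=(\psi_1(rz),\psi_2(rz))$$
on the unit ball $B$. We call $N$ the parameter of $\Psi$, and always
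assume that it is large. The unit sphere is $S$, its invariant
probability measure is $\sigma$, and $|dz|$ is arc length. Set
$$Z=\{f=0\},\qquad\Gamma=Z\cap S,\qquad\delta=e^{-N^4},\qquad M=N^8.$$
By Sard's theorem and the independence of the constant term, $0$ is almost
surely a regular value of both $f$ and $f|_S$. We assume this throughout.

The functions $f$ and $g$ are standard Gaussian series for the Fock norm
$\|h\|^2=\frac{N^2}{\pi^2}\int|h|^2e^{-N|z|^2}dm$. Let $a_p^2=N^p/p!$. Then
$a_p^2\leq e^N$ and $a_p^2\leq(eN/p)^p$ for all $p$, and $a_p\geq1$ for
$p\leq N$. By Stirling's formula,
\begin{equation}\label{Stirling}
\log a_p^2=NA(p/N)+O(\log N)\qquad\text{for }p=O(N).
\end{equation}
On the space $\cH_p$ of homogeneous polynomials of degree $p$,
\begin{equation}\label{Homog}
\|h\|^2=(p+1)a_p^{-2}\int_S|h|^2d\sigma,
\end{equation}
and every $L^2(\sigma)$-orthonormal basis $(h_q)$ of $\cH_p$ satisfies
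$\sum|h_q|^2=p+1$ on $S$. In one variable we use the form
$F_0(h)=\frac N\pi\int_\C|h|^2e^{-N|\lambda|^2}dm$, for which the
functions $e_q=a_q\lambda^q$ are orthonormal.

For a positive Hermitian form $T$ on a space of functions, let
$$k_T(w)=\sup\{|h(w)|^2:T(h)\leq1\}$$
be its reproducing kernel on the diagonal. We will use three standard
facts.
\begin{enumerate}
\item[(D1)] For forms $H>0$ and $W\geq0$, the number $\det(I+H^{-1}W)$
increases with $W$, decreases with $H$, and decreases when both forms are
restricted to a subspace.
\item[(D2)] The determinant of one positive form relative to another is
the product of the relative determinants of the quotient forms along any
filtration.
\item[(D3)] A principal submatrix $T_J$ of a positive matrix $T$ satisfies
$\log\det T_J\geq\sum_{q\in J}(\log T)_{qq}$. (Apply Jensen's inequality
to each eigenvector of $T_J$.)
\end{enumerate}

Fix a constant $D\geq3$ and an integer $d$ with $DN\leq d\leq(D+1)N$. Let
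$\cP_d$ be the space of polynomials on $\C^2$ of degree at most $d$. For a
finite measure $\mu$ with compact support, let $T_\mu$ be the operator on
$(\cP_d,\|\cdot\|)$ with quadratic form $\int|h|^2d\mu$, and define
$$\cD(\mu)=\det(I+T_\mu).$$

Finally, choose independent uniform points $\xi_j\in S$,
$j\in{\mathbb Z}/(d+1){\mathbb Z}$, independently of $\Psi$. Let
$\ell_j=\C\xi_j$ and $\gamma_j=\ell_j\cap S$. We identify $\ell_j$ with
$\C$ by $\lambda\mapsto\lambda\xi_j$, and $f'$ denotes the derivative in
$\lambda$. Let $l_j$ be a linear form with
$|l_j(z)|=\sqrt e\,\dist(z,\ell_j)$. This normalization gives
$E\log|l_j(z)|=0$ for $z\in S$.

\section{Common results}

This section contains three elementary lemmas, on the size of $\Psi$, on
the random lines, and on the function $A$.

\begin{lemma}\label{Growth}
Fix $R\geq3$. Outside an event of probability at most $e^{-N^4/2}$:
\begin{enumerate}
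\item[a)] $|\Psi(z)|\leq N^4e^{N|z|^2/2}$ for $|z|\leq R$, and
$|\Psi(0)|\geq\delta$;
\item[b)] $|\Psi|\geq\delta$ on $S$, and $|f|\geq\delta$ on every
$\gamma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
With probability $1-O(e^{-N^4})$, the coefficients of both functions
satisfy $|\omega_j|\leq N^2+|j|$, and $|\Psi(0)|\geq\delta$. By
Cauchy--Schwarz the terms of degree at most $3R^2N$ then contribute
$O(N^3)e^{N|z|^2/2}$. The remaining terms contribute $o(1)$, because
$a_p^2\leq(eN/p)^p$. This proves a).

By a) and Cauchy's estimate, $\Psi$ is $e^N$-Lipschitz on $\overline B$.
Take nets of mesh $\delta e^{-N}$, with $O((e^N/\delta)^3)$ points on $S$
and $O(Ne^N/\delta)$ points on the circles. At each point,
$\Prob(|\Psi|\leq2\delta)=O(\delta^4)$ and
$\Prob(|f|\leq2\delta)=O(\delta^2)$. A union bound gives b).
\end{proof}

\begin{lemma}\label{Lines}
Let $\eta=1/(2M)$. With probability tending to one,
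$\dist(\gamma_i,\ell_j)\geq\eta$ for all $i\neq j$, and for every cyclic
interval $I$ of indices the product $Q_I=\prod_{j\in I}l_j$ satisfies, for
$z\in S$,
$$|Q_I(z)|\leq e^{N^{2/3}},\qquad
|Q_I(z)|\geq e^{-N^{2/3}}\ \text{ if }\ \min_{j\in I}\dist(z,\ell_j)\geq\eta.$$
\end{lemma}

\begin{proof}
The first assertion fails with probability $O(N^2\eta^2)$. For fixed
$z\in S$, the variables $\log\max(|l_j(z)|,\eta)$ are independent, are
$O(\log N)$, and have mean $O(\eta^2)$. By Hoeffding's inequality their
sum over $I$ exceeds $\frac12N^{2/3}$ in modulus with probability at most
$2\exp(-cN^{1/3}/\log^2N)$. The sum is $O(N/\eta)$-Lipschitz in $z$, so a
union bound over $I$ and over a net of polynomial size suffices.
\end{proof}

The function $A$ increases from $0$ to $1$ on $[0,1]$ and decreases back to
$0$ on $[1,e]$. For $x\in[0,1]$ let $x^*\in[1,e]$ be the point with
$A(x^*)=A(x)$, and put
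$$\alpha(x)=x^*-x.$$
We set $\alpha(x)=0$ for $x>1$, so that $\alpha$ is continuous. Then
\begin{equation}\label{Kappa}
\kappa=2\int_0^1\int_0^{\alpha(x)}\big(A(x+s)-A(x)\big)\,ds\,dx.
\end{equation}
On the unit disc $\D$ write
$$\phi_w(\lambda)=\frac{\lambda-w}{1-\overline w\lambda},\qquad
G(\lambda,w)=-\log|\phi_w(\lambda)|^2,$$
and recall that $\frac1\pi\int_\D G(\lambda,w)\,dm(\lambda)=1-|w|^2$.

\begin{lemma}\label{Alpha}
There is a finite positive measure $\tau$ on $\D$ such that
$\alpha(|\lambda|^2)=\int G(\lambda,w)\,d\tau(w)$ for $\lambda\in\D$.
\end{lemma}

\begin{proof}
Let $h(x)=-x\alpha'(x)$ and $u=\log(x^*/x)$, which is a decreasing function
of $x$. The relation $A(x^*)=A(x)$ gives
$$\log x^*=1-b,\qquad\log x=1-b-u,\qquad\text{where }b=\frac u{e^u-1}.$$
Since $dx^*/dx=\log x/\log x^*$, we have $h=ue^{1-b-u}/(1-b)$. Using
$db/du=b(1-b-u)/u$, we find
$$u\,\frac{d\log h}{du}=1-u-b^2\,\frac{b+u-1}{1-b}.$$
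Now $2b+u=u\coth(u/2)\geq2$. Hence the last fraction is at least $1$, and
$b^2\geq1-u$. So $h$ decreases in $u$ and increases in $x$, from $h(0+)=0$
to $h(1-)=2$. Therefore
$$\alpha(x)=\int_x^1h(y)\frac{dy}y=\int_0^1\log\frac1{\max(x,y)}\,dh(y).$$
For $x=|\lambda|^2$, the last integrand is the mean of $G(\lambda,w)$ over
the circle $|w|^2=y$.
\end{proof}

\section{Invariance under unitary changes of the pair, and general position}

Conditioning on a hole could force the curve $Z$ into a very special
position. We use the invariance of the law of $(f,g)$ under $U(2)$ to show
that this can be avoided.

\begin{deff}
The pair $\Psi$, together with the lines, is \emph{regular} if $\Psi$ has
no zero in $\overline B$, the conclusions of Lemma \ref{Growth} (with
$R=3$) and Lemma \ref{Lines} hold, and:
\begin{enumerate}
\item[(R1)] $\Gamma$ has length at most $M$;
\item[(R2)] for each $j$, $\dist(Z,\gamma_j)\geq1/M$, and $|g|\leq M|f|$ on
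$\gamma_j$;
\item[(R3)] for each $j$, $f$ has at most $M$ zeros on $\ell_j\cap B$, and
$|g|\leq M|f'|$ at each of them.
\end{enumerate}
\end{deff}

Choose $U\in U(2)$ and $\rho\in[1-\frac2N,1-\frac1N]$ uniformly and
independently of everything else, and put
$\widetilde\Psi(z)=U\Psi(\rho z)$. Given $U$ and $\rho$, the pair
$\widetilde\Psi$ has the law of $\Psi$ with parameter $\rho^2N=N+O(1)$.
Its regularity is understood with respect to that parameter.

\begin{lemma}\label{Invariance}
Uniformly over events $\cE\subset Hole_r$ determined by $\Psi$,
$$\Prob\big(\cE\cap\{\widetilde\Psi\text{ is not regular}\}\big)
\leq o(1)\Prob(\cE)+e^{-N^4/3}.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{Growth} to $\Psi$ and to $\widetilde\Psi$, and Lemma
\ref{Lines} to the lines. It then suffices to fix a map $\Psi$ which
satisfies Lemma \ref{Growth} a) and has no zero in $B$, and to show that
(R1)--(R3) hold for $\widetilde\Psi$ with probability $1-O(1/N)$ over $U$,
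$\rho$ and the lines. In this proof $(f,g)$ denotes $U\Psi$.

The ratio $|f(0)|^2/|\Psi(0)|^2$ is uniform on $[0,1]$. By Jensen's formula
there is a variable $n=n(U)$, with $En=O(N^4)$, which bounds the number of
zeros of $f$ in $B(0,2)$ on every line through $0$. By Crofton's formula,
$Z\cap B(0,2)$ has area $O(n)$. By the coarea inequality, the expected
length of $Z\cap\rho S$ is $O(N^5)$. Markov's inequality now gives (R1) and
the first half of (R3).

By Lelong's lower bound for the area of a curve in a ball,
$Z\cap B(0,\frac32)$ is covered by $O(n\eta^{-2})$ balls of radius $\eta$,
for any small $\eta$. The circle $\rho\gamma_j$ passes within $2\eta$ of a
given point with probability $O(N\eta^3)$. So the probability that some
circle passes within $\eta$ of $Z$ is $O(N^6\eta)$. This gives the first
half of (R2).

On a fixed line, the spherical derivative $\vartheta=|f'g-fg'|/|\Psi|^2$ of
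$f/g$ does not depend on $U$. The area formula gives, for $v\geq0$,
$$E_U\sum_{x\in\D,\ f(x)=0}v(x)=\frac1\pi\int_\D v\,\vartheta^2\,dm.$$
At a zero of $f$ we have $\vartheta=|f'/g|$. The choice
$v=\vartheta^{-2}1_{\{\vartheta>0\}}$ shows that $E_U\sum|g/f'|^2\leq1$,
which gives the second half of (R3). The choice $v=1$ shows that
$\int_\D\vartheta^2dm=O(N^4)$. Hence the image of $\rho\gamma_j$ under
$f/g$ has expected spherical length $O(N^3)$. A curve of length $L$ on the
sphere passes within $\eta$ of a uniform point with probability
$O((L+1)\eta)$. This gives the second half of (R2).
\end{proof}

\section{An estimate for random Toeplitz determinants}

\begin{proposition}\label{Moment}
Let $\nu$ be a nonrandom finite measure with compact support in $\C^2$.
Let $\chi\geq0$ be a bounded measurable function on $\C^2\times\C$, and
suppose that $\frac1\pi\iint\chi(z,w)\,dm(w)\,d\nu(z)\leq L$, where
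$L\geq1$. Then
$$E\,\cD\big(\chi(z,f(z))\,\nu\big)\leq e\,L^{\dim\cP_d}.$$
\end{proposition}

\begin{proof}
Let $K_d$ be the reproducing kernel of $\cP_d$. The Fredholm expansion of
the determinant is
$$\sum_{k\leq\dim\cP_d}\frac1{k!}\int\det\big(K_d(z_i,z_j)\big)_{i,j\leq k}
\prod_{i\leq k}\chi(z_i,f(z_i))\,d\nu(z_i).$$
The covariance matrix of $(f(z_i))_{i\leq k}$ dominates
$(K_d(z_i,z_j))$. So wherever the latter matrix is invertible, this vector
has density at most $\pi^{-k}/\det(K_d(z_i,z_j))$. The $k$-th term
therefore has expectation at most $L^k/k!$.
\end{proof}

Let $\chi_0(w)=1_{\{|w|\leq e^N\}}/(|w|^2+\delta^2)$, so that
$\int\chi_0\,dm=O(N^4)$, and let $\gamma=\bigcup_j\gamma_j$. With
$|df|^2=|\partial_1f|^2+|\partial_2f|^2$, define
$$\mu_1=\frac{|dz|}{|df|^2}\Big|_\Gamma+\chi_0(f)\,|dz|\Big|_\gamma,
\qquad\mu_2=\chi_0(g)\,|dz|\Big|_{\Gamma\cup\gamma}.$$
Our first main lemma says that the determinants of these measures are
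rarely large.

\begin{lemma}\label{First}
$E\big[\cD(\mu_1)\cD(\mu_2)\,1_{\{\Psi\text{ is regular}\}}\big]
\leq e^{O(N^2\log N)}$.
\end{lemma}

\begin{proof}
Condition on the lines. Given $f$ satisfying (R1), Proposition
\ref{Moment} applies to $g$ with $L=O(MN^4)$. It bounds the conditional
expectation of $\cD(\mu_2)$ by $e^{O(N^2\log N)}$.

By the coarea formula, as $\eps\to0$ the measures
$(\pi\eps^2)^{-1}1_{\{|f|<\eps\}}\,d{\rm Vol}_S$ converge weakly to
$|dz|/{\rm Jac}(f|_S)$ on $\Gamma$. Moreover ${\rm Jac}(f|_S)\leq|df|^2$.
Add the second part of $\mu_1$ to these measures. Proposition \ref{Moment}
applies with $L=O(N^5)$, uniformly in $\eps$, and Fatou's lemma gives
$E\cD(\mu_1)\leq e^{O(N^2\log N)}$.
\end{proof}

\section{The second main lemma}

This section is deterministic and takes place in one variable. We are
given the following data.
\begin{enumerate}
\item[(i)] An entire function $f$ with
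$|f(\lambda)|\leq Me^{N|\lambda|^2/2}$ for $|\lambda|\leq2$. Its zeros in
$\overline\D$ are simple and form a set
$X\subset\{|\lambda|\leq1-1/M\}$ of at most $M$ points.
\item[(ii)] Functions $b_1,b_2$ on $X$ with $0<|b_i|\leq M|f'|$.
\item[(iii)] Positive definite Hermitian forms $P_1,P_2$ on $\C^X$ which
are dual for the bilinear pairing $\sum_Xu(x)v(x)$, so that
$P_2=(P_1^{-1})^T$ as matrices, and which satisfy
$P_i(\phi_wu)\leq P_i(u)$ for all $w\in\D$.
\end{enumerate}
Define
\begin{equation}\label{Ti}
T_i(h)=\int_{|\lambda|=1}\Big|\frac hf\Big|^2\frac{|d\lambda|}{2\pi}
+P_i\Big(\frac{h|_X}{b_i}\Big).
\end{equation}
Let $V$ be the space of polynomials of degree at most $N$, let
$\widetilde T_i$ be the matrix of $T_i|_V$ in the basis $(e_q)$, and put
$$\Lambda_i(q)=\big(\log(\widetilde T_i+e^{-N})\big)_{qq}\ \geq-N.$$

\begin{lemma}\label{Second}
Uniformly over all such data,
$$\sum_{q\leq N}\alpha(q/N)\big(\Lambda_1(q)+\Lambda_2(q)\big)\geq-o(N^2).$$
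\end{lemma}

Thus one of the two forms can be exponentially smaller than $F_0$ only if
the other compensates. We prove this one spectral level at a time. Let
$\Theta=e^{N^{4/5}}$, fix $t_1,t_2>0$ with $t_1t_2=1$, and put
$$\varrho_i(w)=e^{-N|w|^2}\,k_{(F_0+\Theta^2t_iT_i)|_V}(w)\in[0,1].$$
Roughly, $\varrho_i$ is the density of the polynomials on which $t_iT_i$ is
smaller than $F_0$. We will show that, uniformly in $t_1$,
\begin{equation}\label{Level}
\int_\D\alpha(|w|^2)(\varrho_1+\varrho_2)\,dm
\leq\int_\D\alpha(|w|^2)\,dm+o(1).
\end{equation}

The hypotheses are symmetric in $i$, so we may assume $t_1\geq1$. Fix a
small $\eps>0$. Until $\eps$ is sent to zero, error terms depend only on
$N$ and $\eps$. Let $\mu$ be the measure $\frac N\pi e^{-N|\lambda|^2}dm$
restricted to $|\lambda|\leq1-\eps$. On the Hardy space $H^2(\D)$ consider
the forms
$$H_1(h)=\int_{|\lambda|=1}\Big|\frac hf\Big|^2\frac{|d\lambda|}{2\pi},\qquad
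H_2(h)=\Theta^{-2}e^{-N}\int_{|\lambda|=1}|h|^2\frac{|d\lambda|}{2\pi},$$
$$W_i(h)=\Theta\,t_iP_i(h|_X/b_i),\qquad F(h)=\int|h|^2d\mu.$$
We have $H_2\leq H_1$ everywhere, and $\Theta^2H_2\leq F_0$ on $V$. Hence
$\Theta(H_i+W_i)+F\leq(1+\Theta^{-1})(F_0+\Theta^2t_iT_i)$ on $V$. Writing
$k_i=k_{H_i+W_i+F}$, we obtain
\begin{equation}\label{Kernels}
k_i(w)\geq k_{\Theta(H_i+W_i)+F}(w)\geq
\frac{e^{N|w|^2}\varrho_i(w)}{1+\Theta^{-1}}.
\end{equation}
Let $J_i:(H^2(\D),H_i+W_i)\to L^2(\mu)$ be the restriction map. The
operator $L_i=J_iJ_i^*$ is of trace class, and we define
$$U_i(w)=\log\det(I+L_i)-\log\det(I+|\phi_w|^2L_i).$$
The next two lemmas bound $U_i$ from above and from below.

\begin{lemma}\label{Above}
If $|w|\leq1-\eps$ and $\dist(w,X)\geq1/M$, then
$$U_1(w)+U_2(w)\leq N-\log\max\big(k_1(w),k_2(w)\big)+o(N).$$
\end{lemma}

\begin{proof}
Write $\phi=\phi_w$ and $W^\phi(h)=W(\phi h)$. We drop the index $i$ for
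the moment, and abbreviate $[W]=\det(I+H^{-1}W)$. Then
$U=\log[W+F]-\log[W+F^\phi]$.

Multiplication by $\phi$ is an $H$-isometry onto the hyperplane
$\{h(w)=0\}$. So $[W^\phi+F^\phi]$ is the determinant of the compression of
$I+H^{-1}(W+F)$ to that hyperplane. By Cramer's rule it equals
$[W+F]\,k(w)/k_H(w)$. Therefore
\begin{equation}\label{Szego}
U=\log k_H(w)-\log k(w)-\Delta,\qquad
\Delta=\log\frac{[W+F^\phi]}{[W^\phi+F^\phi]}.
\end{equation}

Let $Y(u)=\min\{(H+F^\phi)(h):h|_X=bu\}$ for $u\in\C^X$, and let $P$ stand
for $t_iP_i$. Both $W$ and $W^\phi$ factor through $h|_X$, so
$$\Delta=\log\frac{\det(Y+\Theta P)}{\det(Y+\Theta P^\phi)}.$$
Since $P^\phi\leq P$, this decreases with $Y$, by (D1). To bound $Y(u)$,
use
$$h(\lambda)=\sum_{x\in X}\frac{b(x)u(x)}{f'(x)}\,\frac{f(\lambda)}{\lambda-x}.$$
By (i) and the maximum principle on discs of radius $1/N$,
$|f(\lambda)/(\lambda-x)|\leq CNMe^{N|\lambda|^2/2}$ on $\D$. On the unit
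circle, $|\lambda-x|\geq1/M$. With (ii) this gives
$Y(u)\leq N^{O(1)}\sum|u(x)|^2$. As $|\phi|\geq1/(2M)$ on $X$, we get
$Y\leq\Theta|\phi|^2$, where $\phi$ is now regarded as a diagonal matrix.
Hence
$$\Delta\geq\log\frac{\det(|\phi|^2+P)}{\det(|\phi|^2+\overline\phi P\phi)}
=\log\frac{\det(I+|\phi|^{-2}P)}{\det(I+P)}
\geq\sum_{x\in X}G(x,w)\Big(\frac P{I+P}\Big)_{xx}.$$
The last step is Jensen's inequality for the probability measure
$\det P_J/\det(I+P)$ on subsets $J\subset X$, under which $x\in J$ has
probability $(P(I+P)^{-1})_{xx}$. Since $t_2P_2=((t_1P_1)^{-1})^T$, these
diagonal entries for $i=1$ and $i=2$ add up to one. Thus
\begin{equation}\label{Duality}
\Delta_1+\Delta_2\geq\sum_{x\in X}G(x,w).
\end{equation}

The outer factor of $f$ is $f/\prod_{x\in X}\phi_x$. Consequently
$$k_{H_1}(w)=\frac{|f(w)|^2e^{\sum_XG(x,w)}}{1-|w|^2},\qquad
k_{H_2}(w)=\frac{\Theta^2e^N}{1-|w|^2}.$$
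Combining this with (\ref{Szego}) and (\ref{Duality}),
$$U_1+U_2\leq N+\log|f(w)|^2-\log k_1(w)-\log k_2(w)+o(N).$$
Finally $W_i(f)=0$ and $(H_i+F)(f)\leq1+NM^2$. So both $k_1(w)$ and
$k_2(w)$ are at least $|f(w)|^2/(1+NM^2)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{Below}
If $|w|\leq1-\eps$, then
$$U_i(w)\geq\frac N\pi\int_{|\lambda|\leq1-\eps}G(\lambda,w)\varrho_i(\lambda)\,dm-o(N).$$
\end{lemma}

\begin{proof}
Drop the index $i$ and let $K=L(I+L)^{-1}$. Since $H+W\geq H_2$, the
operator $L$ is dominated by one with eigenvalues
$\Theta^2e^NF(\lambda^q)$, $q\geq0$. For $q\geq N$ the inequality
$x^Ne^{-Nx}\leq e^{-N}$ gives
$F(\lambda^q)\leq Ne^{-N}(1-\eps)^{2(q-N)}$. It follows that
$\tr K\leq3N$, and that $L$ has at most $6N$ eigenvalues above $1$.

We first find a spectral projection of $L$ which almost commutes with
multiplication operators. By the pigeonhole principle there is
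$\beta\in[e^{N^{1/4}},e^{N^{3/4}}]$ such that only $O(\sqrt N)$
eigenvalues lie in $(\beta e^{-N^{1/4}},\beta]$. Let $\Pi$ and $\Pi_0$ be
the spectral projections for $(\beta,\infty)$ and
$[0,\beta e^{-N^{1/4}}]$. By (iii), multiplication by $\lambda=\phi_0$ is
a contraction for $H+W$. Hence
$\beta\,\lambda\Pi\overline\lambda\leq\lambda L\overline\lambda\leq L$, and
so $\|\Pi_0\lambda\Pi\|^2\leq e^{-N^{1/4}}$. In the Hilbert--Schmidt norm
this gives $\|(I-\Pi)\lambda\Pi\|_2^2=O(\sqrt N)$. Multiplication by
$\lambda$ is normal on $L^2(\mu)$, so
$\|\Pi\lambda(I-\Pi)\|_2=\|(I-\Pi)\lambda\Pi\|_2$. Therefore
$$\iint|x-y|^2|\Pi(x,y)|^2d\mu(x)d\mu(y)=\|[\lambda,\Pi]\|_2^2=O(\sqrt N).$$
The function $v=1-|\phi_w|^2$ takes values in $[0,1]$ and has Lipschitz
constant $O(1)$. Hence $\|[v,\Pi]\|_2=O(N^{1/4})$, and for each fixed $j$,
$$\big|\tr(\Pi v\Pi)^j-\tr(v^j\Pi)\big|\leq j\,\|[v,\Pi]\|_2\|\Pi\|_2=o(N).$$

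Fix $n$ and let $G_n=\sum_{j=1}^nv^j/j$. Since
$K\geq\frac\beta{1+\beta}\Pi$,
$$U=-\log\det(I-v^{1/2}Kv^{1/2})
\geq\sum_{j=1}^n\frac1j\Big(\frac\beta{1+\beta}\Big)^j\tr(\Pi v\Pi)^j
\geq\tr(G_n\Pi)-o(N).$$
Next, $L(L+\Theta)^{-1}\leq\Pi+\frac{1+\beta}\Theta K$, and the last term
has trace $o(1)$. The integral kernel of
$L(L+\Theta)^{-1}=J(J^*J+\Theta)^{-1}J^*$ has diagonal
$k_{\Theta(H+W)+F}$. So (\ref{Kernels}) gives
$$U\geq\frac N\pi\int_{|\lambda|\leq1-\eps}G_n\,\varrho\,dm-o(N).$$
As $n\to\infty$, $\int_\D(G(\cdot,w)-G_n)\,dm\to0$, uniformly for
$|w|\leq1-\eps$ by Dini's theorem. Since $\varrho\leq1$, this completes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Second}]
Let $\varrho=\varrho_1+\varrho_2$, and consider the compact set
$$\Omega=\{w:\ |w|\leq1-\eps,\ \dist(w,X)\geq1/M,\ \varrho(w)\geq\eps\}.$$
On $\Omega$ we have $\log\max(k_1,k_2)\geq N|w|^2-O(1)$, by
(\ref{Kernels}). Lemmas \ref{Above} and \ref{Below} therefore give, for
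$w\in\Omega$,
\begin{equation}\label{Domination}
\frac1\pi\int_\Omega G(\lambda,w)\varrho(\lambda)\,dm-(1-|w|^2)\leq o(1).
\end{equation}
We now argue as in the classical domination principle. The left side of
(\ref{Domination}) is continuous on $\overline\D$, vanishes on the circle,
and is subharmonic off $\Omega$. So (\ref{Domination}) holds for all
$w\in\D$. Integrating it against the measure $\tau$ of Lemma \ref{Alpha},
$$\int_\Omega\alpha(|\lambda|^2)\varrho\,dm\leq\int_\D\alpha(|\lambda|^2)\,dm+o(1).$$
Also $\int_{\D\setminus\Omega}\varrho\,dm=O(\eps+1/M)$ with an absolute
constant. As $\eps$ is arbitrary, (\ref{Level}) is proved.

Put $K_i(t)=(I+\Theta^2t\widetilde T_i)^{-1}$. Since $\alpha(|w|^2)$ is
radial,
$$\frac N\pi\int_\D\alpha(|w|^2)\varrho_i\,dm
=\sum_{q\leq N}K_i(t_i)_{qq}\int_0^\infty\alpha(y/N)\frac{y^qe^{-y}}{q!}\,dy.$$
By Chebyshev's inequality the last integral is $\alpha(q/N)+o(1)$,
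uniformly in $q\leq N$. So (\ref{Level}) says that, uniformly in real $s$,
\begin{equation}\label{LevelTwo}
\sum_{q\leq N}\alpha(q/N)\big(I-K_1(e^s)-K_2(e^{-s})\big)_{qq}\geq-o(N).
\end{equation}
On the other hand,
\begin{align*}
\int_{-N}^NK_i(e^s)\,ds
&=\log(\Theta^2\widetilde T_i+e^N)-\log(\Theta^2\widetilde T_i+e^{-N})\\
&\geq N-2\log\Theta-\log(\widetilde T_i+e^{-N}).
\end{align*}
Integrating (\ref{LevelTwo}) over $-N\leq s\leq N$ gives the lemma.
\end{proof}

\section{Proof of the main results}

We return to $\C^2$, and first show that a regular pair supplies the data
of the previous section on each line.

\begin{lemma}\label{Residue}
Let $\Psi$ be regular. On each line $\ell_j$ there are forms $P_1,P_2$
such that {\rm(i)--(iii)} hold for $f|_{\ell_j}$, with $b_1=f'$ and
$b_2=g$, and such that the forms {\rm(\ref{Ti})} satisfy
$$T_i(h|_{\ell_j})\leq e^{3N^{2/3}}\int|Q_Ih|^2d\mu_i$$
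for every polynomial $h$ on $\C^2$ and every cyclic interval $I$ not
containing $j$.
\end{lemma}

\begin{proof}
Here $X=Z\cap\ell_j\cap B$. Conditions (i) and (ii) follow from
regularity, since $g\neq0$ on $X$. Take unitary coordinates
$(\lambda,\zeta)$ with $\ell_j=\{\zeta=0\}$. The form
$$\varpi=\frac{d\zeta}{\partial_\lambda f}=-\frac{d\lambda}{\partial_\zeta f}$$
is holomorphic on $Z$, and $|\varpi|=|dz|/|df|$. Let $\varphi$ be
holomorphic on $Z$ near $Z\cap\overline B$. The residue theorem on
$Z\cap B$ gives
$$\sum_X\frac{\varphi h}{f'}=\frac1{2\pi\sqrt{-1}}\int_\Gamma\frac{\varphi h}\zeta\,\varpi.$$
By (R2), $|\zeta|\geq1/(2M)$ on $\Gamma$. Hence
\begin{equation}\label{Pairing}
\Big|\sum_X\frac{\varphi h}{f'}\Big|^2
\leq M^2\int_\Gamma|\varphi|^2|dz|\int_\Gamma\frac{|h|^2}{|df|^2}|dz|.
\end{equation}

Define $P_2(u)$ as the infimum of $\int_\Gamma|\varphi|^2|dz|$ over all such
$\varphi$ with $\varphi|_X=u$. This is a Hermitian form. It is positive
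definite by (\ref{Pairing}), because $h|_X$ is arbitrary. Since
$|\phi_w(\lambda)|\leq1$ on $\overline B$, multiplication by $\phi_w$
contracts $P_2$. It therefore also contracts the dual form, which we call
$P_1$. This is (iii).

By (\ref{Pairing}), $P_1(h/f')\leq M^2\int_\Gamma|h|^2d\mu_1$. Because
$\Psi$ has no zero in $\overline B$, the function $h/g$ is an admissible
choice of $\varphi$. As $|g|\geq\delta$ on $\Gamma$, we get
$P_2(h/g)\leq2\int_\Gamma|h|^2d\mu_2$. On $\gamma_j$ we have
$|f|^{-2}\leq2\chi_0(f)$ and $|f|^{-2}\leq(M^2+1)\chi_0(g)$. Altogether,
$$T_i(h|_{\ell_j})\leq2M^2\int_{\Gamma\cup\gamma_j}|h|^2d\mu_i.$$
Finally $|Q_I|\geq e^{-N^{2/3}}$ on $\Gamma\cup\gamma_j$, by Lemma
\ref{Lines} and (R2).
\end{proof}

We next factor the determinants. Fix a starting index $j_0$, and for
$0\leq s\leq d$ let $Q_s=l_{j_0}l_{j_0+1}\cdots l_{j_0+s-1}$. The subspaces
$Q_s\cP_{d-s}$ filter $\cP_d$. The map $Q_sh\mapsto h|_{\ell_{j_0+s}}$
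identifies the $s$-th quotient with the polynomials in $\lambda$ of degree
at most $d-s$. Let $\mathsf F_s$ and $\mathsf G_{i,s}$ be the quotient forms
induced by $\|h\|^2$ and by $\|h\|^2+\int|h|^2d\mu_i$. By (D2),
\begin{equation}\label{Factor}
\log\cD(\mu_i)=\sum_{s=0}^dc_{i,s},\qquad
c_{i,s}=\log\det(\mathsf F_s^{-1}\mathsf G_{i,s})\geq0.
\end{equation}
Extend $h(\lambda)$ to $\C^2$ as $h(\langle z,\xi_{j_0+s}\rangle)$. By
(\ref{Homog}) and Lemma \ref{Lines},
\begin{equation}\label{Quotient}
\mathsf F_s(h)\leq e^{3N^{2/3}}F_0(\lambda^sh).
\end{equation}
For $0\leq\theta\leq\frac14$ put
$$\kappa(\theta)=2\int_0^1\int_\theta^{\theta+\alpha(x)}\big(A(x+s)-A(x)\big)\,ds\,dx.$$
The integrand vanishes at $s=0$ and at $s=\alpha(x)$. So by (\ref{Kappa}),
$\kappa(0)=\kappa$ and $\kappa(\theta)=\kappa-o(\theta)$ as $\theta\to0$.

\begin{proposition}\label{Large}
Fix $\theta\in[0,\frac14]$. If $\Psi$ is regular, the average over $j_0$ of
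$\sum_{s\geq\theta N}(c_{1,s}+c_{2,s})$ is at least
$(\kappa(\theta)-o(1))N^3$.
\end{proposition}

\begin{proof}
Let $s_0=\lceil\theta N\rceil$, and for $s\geq s_0$ let
$$J=J_s=\{q\leq N:\ s-s_0<N\alpha(q/N)\}.$$
For $q\in J_s$ we have $s+q\leq3N\leq d$. Let $\Sigma$ be the diagonal
matrix with entries $a_{s+q}^2/a_q^2\leq e^N$, $q\in J_s$. Use the forms of
Lemma \ref{Residue} on the line $\ell_{j_0+s}$. That lemma gives
$\mathsf G_{i,s}\geq\mathsf F_s+e^{-3N^{2/3}}T_i$. By (\ref{Quotient}), (D1)
and (D3),
\begin{align*}
c_{i,s}&\geq\log\det\Sigma+\log\det\big(\Sigma^{-1}+(\widetilde T_i)_J\big)-O(N^{5/3})\\
&\geq\sum_{q\in J_s}\Big(\log\frac{a_{s+q}^2}{a_q^2}
+\Lambda_i^{(j_0+s)}(q)\Big)-O(N^{5/3}),
\end{align*}
where the superscript indicates the line.

Sum over $i$ and $s$. By (\ref{Stirling}), the first terms give
$(\kappa(\theta)+o(1))N^3$. Averaging over $j_0$ replaces
$\Lambda_i^{(j_0+s)}(q)$ by its mean $\overline\Lambda_i(q)$ over all the
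lines. Each $q$ belongs to $\lceil N\alpha(q/N)\rceil$ of the sets $J_s$,
and $\overline\Lambda_i\geq-N$. So the second terms give at least
$$N\sum_{q\leq N}\alpha(q/N)\big(\overline\Lambda_1(q)+\overline\Lambda_2(q)\big)-O(N^2).$$
By Lemma \ref{Second}, applied on each line, this is at least $-o(N^3)$.
\end{proof}

\medskip\noindent
{\bf Theorem \ref{Hole}.} {\it As $r\to\infty$,
$\log\Prob(Hole_r)=-(\kappa+o(1))r^6$.}

\begin{proof}
By (\ref{Factor}) and Proposition \ref{Large} with $\theta=0$, every
regular pair satisfies $\cD(\mu_1)\cD(\mu_2)\geq e^{(\kappa-o(1))N^3}$.
Lemma \ref{First} then gives
$\Prob(\Psi\text{ is regular})\leq e^{-(\kappa-o(1))N^3}$. The same bound
holds for $\widetilde\Psi$, and Lemma \ref{Invariance} yields
$$\Prob(Hole_r)\leq e^{-(\kappa-o(1))N^3}.$$

For the opposite inequality we construct a hole. Let
$n=\lceil N^{2/3}\rceil$, and choose $\Phi\in\cH_n$ with
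$$\max_S|\Phi|=1,\qquad\int_S\log|\Phi|^2d\sigma\geq-C\log N.$$
Such a polynomial exists. Indeed, a unitarily invariant Gaussian element of
$\cH_n$ with variance one on $S$ has $E\int\log|\Phi|^2d\sigma=O(1)$ and
$E\max_S|\Phi|^2\leq n+1$, and we normalize a suitable sample. With $k$
ranging over $0\leq k\leq N/n$, put
$$f_0=\sum_{k\text{ even}}a_{nk}\Phi^k,\qquad
g_0=\sum_{k\text{ odd}}a_{nk}\Phi^k,\qquad
\mathfrak m=\max_ka_{nk}|\Phi|^k\geq1.$$
The second differences of $k\mapsto\log a_{nk}$ are at most $-n^2/(2N)$,
which tends to $-\infty$. So at each point, the terms having the same
parity as a largest term, other than that term, have total modulus at most
$\mathfrak m/2$. Hence $\max(|f_0|,|g_0|)\geq\mathfrak m/2$.

Let $\Omega_r$ be the set of functions $h$ with $|h|\leq\mathfrak m/4$ on
$B$. If $f-f_0$ and $g-g_0$ both lie in $\Omega_r$, there is a hole. By
(\ref{Homog}), $\|f_0\|^2+\|g_0\|^2=O(N^2)$. Since $\Omega_r$ is symmetric,
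the Cameron--Martin formula and Jensen's inequality give
\begin{equation}\label{Shift}
\Prob(Hole_r)\geq e^{-O(N^2)}\Prob(f\in\Omega_r)^2.
\end{equation}

Write $f=\sum f_p$ with $f_p\in\cH_p$. We have
$E\max_S|f_p|\leq\sqrt{p+1}\,a_p$. So with probability tending to one,
$\sum_{p>3N}|f_p|\leq\frac18$ on $B$.

For $p\leq3N$ we choose a basis of $\cH_p$ adapted to the powers of
$\Phi$. Let $k(q)=\lfloor\min(q,N)/n\rfloor$. For $k<k(p)$ let $E_k$ be the
orthogonal complement of $\Phi\cH_{p-nk-n}$ in $\cH_{p-nk}$, which has
dimension $n$. Let $E_{k(p)}=\cH_{p-nk(p)}$. Then
$\cH_p=\bigoplus_k\Phi^kE_k$. From $L^2(\sigma)$-orthonormal bases of the
$E_k$ we obtain a basis $u_0,\ldots,u_p$ of $\cH_p$ with
$$|u_q|\leq\sqrt{p+1}\,|\Phi|^{k(q)}\ \text{ on }B,\qquad\int_S|u_q|^2d\sigma\leq1.$$
By induction on the number of summands, its Gram determinant in
$L^2(\sigma)$ is the product, over $1\leq k\leq k(p)$, of the determinants
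of the form $\int|\Phi h|^2d\sigma$ on $\cH_{p-nk}\subset L^2(\sigma)$.
Apply Jensen's inequality to each vector of an orthonormal eigenbasis of
this form. It shows that the logarithm of the $k$-th determinant is at least
$(p-nk+1)\int\log|\Phi|^2d\sigma$. So the Gram determinant is at least
$e^{-O(N^{4/3}\log N)}$.

Consider the event that $f_p=\sum_qx_qu_q$ with
$$|x_q|\leq N^{-3}\min(a_p,a_{nk(q)})\qquad\text{for all }q.$$
On this event $|f_p|\leq(p+1)^{3/2}N^{-3}\mathfrak m$ on $B$. If it occurs
for every $p\leq3N$, then $\sum_{p\leq3N}|f_p|\leq\mathfrak m/8$. On this
event we also have $\|f_p\|\leq1$, so the Gaussian density is at least
$e^{-1}\pi^{-p-1}$ there. By (\ref{Homog}), its probability is at least
$$e^{-O(N^{4/3}\log N)}\prod_{q=0}^p\min\big(1,\,a_{nk(q)}^2/a_p^2\big).$$
The $f_p$ are independent. Multiplying over $p\leq3N$ and using
(\ref{Stirling}),
$$\frac{\log\Prob(f\in\Omega_r)}{N^3}\geq
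-\iint_{0<x<y<3}\big(A(y)-A(\min(x,1))\big)^+dx\,dy-o(1)=-\frac\kappa2-o(1).$$
Together with (\ref{Shift}), this finishes the proof.
\end{proof}

The upper bound has a little room to spare, because
$\kappa(\theta)=\kappa-o(\theta)$. The first $\theta N$ lines can
therefore be used to detect any further irregularity.

\medskip\noindent
{\bf Theorem \ref{Curves}.} {\it Conditioned on $Hole_r$, the function
$r^{-2}\log|\psi_i(rz)|^2$ is within $\eps$ of $|z|^2$ in $L^1(B(0,R))$,
except with probability at most $e^{-cr^6}$.}

\begin{proof}
By symmetry we may take $i=1$. There are $c_0>0$ and finitely many closed
balls $B'\subset B(0,R+1)\setminus\{0\}$ with the following property: every
plurisubharmonic $u\leq|z|^2+c_0$ on $B(0,R+1)$ with
$\int_{B(0,R)}\big|u-|z|^2\big|\,dm>\eps$ satisfies $u\leq|z|^2-c_0$ on one
of the balls. If not, let $c_0\to0$, exhaust a countable base of balls,
and take a sequence of counterexamples. A subsequence converges in
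$L^1_{loc}$ to a plurisubharmonic $u\leq|z|^2$. By Hartogs' lemma,
$\max_{B'}(u-|z|^2)=0$ on every ball of the base. So $u=|z|^2$, which is a
contradiction.

By Lemma \ref{Growth} a) and Theorem \ref{Hole}, it therefore suffices to
show, for one such ball, that
$$\cE=Hole_r\cap\big\{|f|^2\leq e^{N(|z|^2-c_0)}\text{ on }B'\big\}$$
has probability at most $e^{-(\kappa+c)N^3}$ for some $c>0$.

Let $B'=\overline{B(z_0,4\beta)}$. Choose $D>\max_{B'}|z|^2$ and
$0<\theta<\min_{B'}|z|^2$, with $\theta\leq\frac14$. Pass to
$\widetilde\Psi$, and rename its components $f,g$ and its parameter $N$. On
$\cE$ we then have
\begin{equation}\label{Small}
|u_1f+u_2g|^2\leq e^{N(|z|^2-c_0)}
\end{equation}
on $B(z_0,3\beta)$, where $(u_1,u_2)$ is the first row of $U^{-1}$. With
probability tending to one, independently of $\cE$, we have
$|u_2|\geq1/N$, and at least a fixed proportion $c_1>0$ of the lines meet
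$B(z_0,\beta)$. By Lemma \ref{Invariance} we may fix such $U$, $\rho$ and
lines, and bound the probability that $(f,g)$ is regular and satisfies
(\ref{Small}).

Add to $\mu_2$ the measure $e^{-N(|z|^2-c_0)}dm$, restricted to the points
of $B(z_0,3\beta)$ at which (\ref{Small}) holds. Given $f$, this increases
the constant $L$ in Proposition \ref{Moment} by $O(|u_2|^{-2})=O(N^2)$. So
Lemma \ref{First} remains true. Proposition \ref{Large} also remains true,
since the $c_{2,s}$ can only increase.

Now let $s<\theta N$, and suppose that $\ell=\ell_{j_0+s}$ meets
$B(z_0,\beta)$. Then $\D'=\ell\cap B(z_0,2\beta)$ is a disc of radius at
least $\beta$. The sub-mean value inequality on balls of radius $1/N$ gives
$$|Q_sh|^2e^{-N|z|^2}\leq CN^4e^{-c_0N}\int|Q_sh|^2d\mu_2\qquad\text{on }\D'.$$
Also $|Q_s|\geq e^{-N^{2/3}}|\lambda|^s$ on $\ell$. Let $Y$ be the matrix
of the form $\frac N\pi\int_{\D'}|h|^2e^{-N|\lambda|^2}dm$ in the basis
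$(e_p)_{s\leq p\leq d}$, so that $0\leq Y\leq I$. By (\ref{Quotient}) and
the concavity of the logarithm,
$$c_{2,s}\geq\log\det(I+e^{c_0N/2}Y)\geq\tfrac12c_0N\tr Y.$$
The sum $\sum_{p=s}^d|e_p|^2e^{-N|\lambda|^2}$ is the probability that a
Poisson variable of mean $N|\lambda|^2$ lies in $[s,d]$. It tends to one
uniformly on $\D'$, by the choice of $\theta$ and $D$. Hence
$\tr Y\geq\beta^2N/2$.

Average (\ref{Factor}) over $j_0$, using this bound for $s<\theta N$ and
Proposition \ref{Large} for $s\geq\theta N$. The result is
$$\log\big(\cD(\mu_1)\cD(\mu_2)\big)\geq
\big(\kappa(\theta)+\tfrac14c_0c_1\beta^2\theta-o(1)\big)N^3.$$
For small $\theta$ the constant on the right exceeds $\kappa$. Lemma
\ref{First} and Markov's inequality complete the proof.
\end{proof}

\end{document}
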